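\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{examples}[thm]{Examples}
\theoremstyle{remark}
\newtheorem{rmks}[thm]{Remarks}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}

\begin{document}

\title{The Classification of Finite Higher Rank Graph $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the $C^*$--algebras of all finite higher rank graphs without
sources up to stable isomorphism, assuming neither simplicity, aperiodicity
nor pure infiniteness. The primitive ideal space together with ordered
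ideal--related $KK$-theory is a complete invariant, and every equivalence
lifts to an isomorphism. For $2$-graphs, adding the class of the unit gives a
complete isomorphism invariant. The same method shows that the function
algebra of every Drinfeld--Jimbo deformation of a compact connected semisimple
Lie group is a higher rank graph $C^*$--algebra.
\end{abstract}

\maketitle
\tableofcontents

\noindent
When Kumjian and Pask introduced higher rank graph $C^*$--algebras, they
observed that the simple purely infinite ones are classified by $K$-theory
\cite[Theorem 5.5]{kp}. Kirchberg's ideal--related classification \cite{ki},
of which Gabe has given a complete proof \cite{g}, reaches the nonsimple
${\mathcal O}_\infty$--stable ones (see \cite{p} for recent work on this
class). In general, however, the algebra of a finite $k$-graph has infinitely
many ideals and mixes purely infinite with type I subquotients. For $k=1$
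such algebras were classified by Eilers, Restorff, Ruiz and S{\o}rensen
\cite{errs}, using moves from symbolic dynamics which are not available in
higher rank. Extension theory has dealt with mixed algebras having few ideals
or satisfying fullness hypotheses \cite{err,gr}.

In this paper we treat all finite higher rank graphs without sources. We show
that $C^*(\Lambda)\otimes\cK\cong C^*(\Gamma)\otimes\cK$ if and only if the
two primitive ideal spaces may be identified with one space $X$ so that
$KK(X;C^*(\Lambda),C^*(\Gamma))$ contains an invertible element preserving
the order on the $K_0$-groups of subquotients. Moreover every such element is
the class of a stable isomorphism (see \ref{main} and \ref{graphs}). As in
Kirchberg's theorem the invariant is bivariant: we do not prove a universal
coefficient theorem which would reduce it to a list of groups. The space $X$
is described explicitly in \cite{cn}.

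Our second result concerns the range of the construction. Matassa and Yuncken
\cite{my} showed that for a simply connected compact semisimple Lie group $K$
the algebras $C(K_q)$ have a limit at $q=0$, which is the algebra of a higher
rank graph $\Lambda_K$ built from crystal bases. Giselsson \cite{gi1} proved
that $C(K_q)$ is independent of $q\in(0,1)$. To our knowledge the isomorphism
with the limit was known only for special groups, notably $SU(2)$ (see
\cite{hs}) and $SU(3)$ \cite{gi2}. We prove that
$C(K_q)\cong C^*(\Lambda_K)$ for every $K$ (see \ref{quantum}).

The paper is organised as follows. In the first section we show that the
gauge action cuts the primitive ideal space into finitely many tori, over
each of which the algebra is either purely infinite or Morita equivalent to a
commutative algebra. In the second section we prove an absorption theorem for
extensions over a finite dimensional space. It is a variant of results of
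Pimsner, Popa and Voiculescu \cite{ppv} and of Blanchard \cite{bn}, and is
deduced from the case of a point.

In the third section we prove the classification theorem, adding one torus at
a time. The comparison of absorbing extensions follows R{\o}rdam \cite{r},
and the lifting of prescribed classes is in the spirit of Bonkat \cite{bo}.
Two things make the induction possible: homogeneity of the tori forces
absorption with no fullness hypothesis, and each step realises the given
$KK(X)$-class exactly. In the fourth section we pass from stable isomorphism
to isomorphism, for $k\le2$ and for algebras without finite dimensional
representations. Finally in \S5 we treat quantum groups, where the idea of
conjugating one Bruhat cell at a time is Giselsson's.

We use the notation of \cite{kp}. All $k$-graphs have no sources, and
$\Lambda$ is {\bf finite} if every $\Lambda^n$ is finite. Apart from
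multiplier and corona algebras, our $C^*$--algebras are separable. For a
locally closed set $Y\subseteq\Prim A$ we write $A(Y)$ for the corresponding
subquotient. The fibre of a $C(Y)$--algebra $I$ at $y$ is denoted $I_y$.

\section{Stratified $C^*$--algebras}

\noindent
In this section we isolate the properties of $C^*(\Lambda)$ on which the
classification depends.

\begin{lem}\label{orbits}
Let $\gamma$ be an action of a torus $G$ on $A$ with finitely many invariant
ideals. Then $X=\Prim A$ has finitely many orbits. Each is locally closed and
is homeomorphic, by the orbit map, to a quotient torus of $G$. Every orbit
lies in the closure of an open orbit, and the partition into orbits depends
only on the topology of $X$.
\end{lem}

\begin{proof}
Fix $P\in X$ and a compact set $C\subseteq G$. Sending $a$ to the function
$t\mapsto\gamma_t^{-1}(a)+P$ gives a homomorphism $A\to C(C,A/P)$ with kernel
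$\bigcap_{t\in C}\gamma_t(P)$. An irreducible representation of $A$ which
kills this kernel is contained in the restriction of an irreducible
representation of $C(C,A/P)$, and the latter factors through a point of $C$.
Hence the closure of $\{\gamma_t(P):t\in C\}$ is the union of the closures of
its points.

If $\gamma_t(P)\subseteq P$ then $\gamma_{t^n}(P)\subseteq\gamma_t(P)$ for
all $n\ge1$. As the powers of $t$ accumulate at $1$, we get
$\gamma_t(P)=P$. Thus no point of an orbit lies in the closure of another
point of that orbit. It follows that the orbit map is closed onto its image,
and that orbits with equal closures coincide. Since orbit closures correspond
to invariant ideals, there are finitely many orbits, partially ordered by
inclusion of closures.

The maximal orbits are the open ones. Their union is the set of points lying
in the closure of no other point, and they are the connected components of
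this set. Removing them and repeating the argument finishes the proof.
\end{proof}

\begin{dfn}
A nuclear $C^*$--algebra $A$ is {\bf stratified} if it carries an action of a
torus (possibly trivial) with finitely many invariant ideals, such that every
orbit $Y\subseteq\Prim A$ is of one of the following types:
\begin{itemize}
\item[(I)] $A(Y)$ is Morita equivalent to a commutative algebra;
\item[(P)] the simple quotients of $A(Y)$ are purely infinite.
\end{itemize}
The orbits are called the {\bf strata} of $A$.
\end{dfn}

\begin{rmks}\label{types}
The action is not part of the data, and by \ref{orbits} the strata do not
depend on it. Stabilisations and quotients by open strata are again
stratified. Suppose $A$ is stable. In type (I) we have
$A(Y)\cong C(Y)\otimes\cK$ as $C(Y)$--algebras by \cite{bgr}, so the positive
cone of $K_0(A(Y))$ is not a group. In type (P) the fibres are Kirchberg
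algebras, so $A(Y)$ is ${\mathcal O}_\infty$--stable by \cite{hrw}. Then
every nonzero projection is properly infinite, and the positive cone is a
group.
\end{rmks}

\begin{prop}\label{strat}
If $\Lambda$ is a finite $k$-graph, then $C^*(\Lambda)$ is stratified by the
gauge action. Its simple subquotients satisfy the UCT.
\end{prop}

\begin{proof}
The algebra is nuclear by \cite[Theorem 5.5]{kp}. By \cite[\S5]{rsy} a
gauge--invariant ideal is generated by the vertex projections it contains,
and the quotient is the algebra of a subgraph without sources. In particular
there are finitely many such ideals.

Let $H$ be a minimal nonempty set of vertices such that $r(\lambda)\in H$
implies $s(\lambda)\in H$, and put $\Gamma=r^{-1}(H)$. The ideal generated by
the $p_v$, $v\in H$, contains $C^*(\Gamma)$ as a full invariant corner. Since
$\Gamma$ is strongly connected, $C^*(\Gamma)$ has no nontrivial invariant
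ideals, so its primitive ideal space is a single orbit. By induction on the
number of vertices it suffices to consider $C^*(\Gamma)$. Its path groupoid
${\mathcal G}$ is minimal.

If $\#\Gamma^n(v)=1$ for all $n$ and $v$, then $\Gamma^\infty$ is finite and
${\mathcal G}$ is transitive with abelian isotropy. This is type (I).

Otherwise choose distinct $\lambda,\mu\in\Gamma^n(v)$ and extend $\lambda$ to
a path $\lambda\nu$ with source $v$. Then
$p_v\sim p_{\lambda\nu}\le p_v-p_\mu$. By strong connectedness every nonzero
projection in $C(\Gamma^\infty)$ dominates one equivalent to $p_v$.

Let ${\mathcal I}$ be the interior of the isotropy of ${\mathcal G}$. For
$m\in{\bf Z}^k$ the set $\{x:(x,m,x)\in{\mathcal I}\}$ is open and invariant,
hence empty or everything. So ${\mathcal I}$ is closed, and
${\mathcal G}/{\mathcal I}$ is a minimal effective ample Hausdorff groupoid
(see \cite[\S2]{sw}). The images of the bisections $Z(\lambda,s(\lambda))$
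give a surjection of $C^*(\Gamma)$ onto the simple algebra
$Q=C^*_r({\mathcal G}/{\mathcal I})$. Every nonzero projection of
$C(\Gamma^\infty)$ is infinite in $Q$, so $Q$ is purely infinite by
\cite[Theorem 4.1]{bcs}. It satisfies the UCT because it is nuclear and has a
Cartan subalgebra \cite{bl}. All simple quotients of $C^*(\Gamma)$ are
isomorphic to $Q$, since they form one orbit.
\end{proof}

\begin{examples}
\begin{itemize}
\item[(i)] Let $E$ be the $1$-graph with two loops at $u$, one loop at $v$,
and an edge with range $u$ and source $v$. Then $C^*(E)$ is an extension of
${\mathcal O}_2$ by $C({\bf T})\otimes\cK$. The algebra of the $2$-graph
$E\times E$ has four strata: a $2$-torus of type (I), and two circles and a
point of type (P).
\item[(ii)] A nuclear $C^*$--algebra with finitely many ideals, each of whose
simple subquotients is elementary or purely infinite, is stratified by the
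trivial action.
\end{itemize}
\end{examples}

\section{An absorption theorem}

\noindent
We start from the theorems of Voiculescu and Kirchberg, in the following form
(see \cite{ek}). Let $E$ be unital and nuclear, and let $J$ be a proper
essential stable ideal which is $\cK$ or is simple and purely infinite. Then
for every unital homomorphism $\sigma:E\to M(J)$ vanishing on $J$ there is an
isometry $V\in M(J)$ with
\begin{equation}\label{point}
V^*aV-\sigma(a)\in J\qquad(a\in E).
\end{equation}
For stable $J$ we identify the Hilbert modules $\ell^2(J)$ and $J$, and we
write $\sigma^\infty$ for the infinite repeat of $\sigma$.

\begin{thm}\label{absorb}
Let $Y$ be a finite dimensional compact metrisable space, $\cE$ a stable
nuclear $C(Y)$--algebra and $I$ an ideal of $\cE$. Suppose that each $I_y$ is
essential in $\cE_y$, and is $\cK$ or is simple and purely infinite. Let
$\rho:\cE\to M(I)$ be the canonical map, and let $\sigma:\cE\to M(I)$ be a
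$C(Y)$--linear homomorphism vanishing on $I$. Then there is a unitary
$W:I\oplus I\to I$ such that
\[
W(\rho(a)\oplus\sigma(a))W^*-\rho(a)\in I\qquad(a\in\cE).
\]
\end{thm}

\begin{proof}
Adjoin a copy of $C(Y)$ to $\cE$ to obtain a unital $C(Y)$--algebra $\cE^+$,
and extend $\rho$ and $\sigma$ unitally. Since $\cE_y$ is stable it has no
unit, so $I_y$ is essential in $\cE_y^+$. We suppress $\rho$ from the
notation.

For a closed set $Z\subseteq Y$ consider the following statement: for every
$b\in I$, every finite $F\subseteq\cE^+$ and every $\epsilon>0$ there is
$v\in I$ with
\begin{equation}\label{dom}
\|(v^*av-b^*\sigma(a)b)(y)\|<\epsilon\qquad(a\in F,\ y\in Z).
\end{equation}
By upper semicontinuity the inequality then holds near $Z$.

Suppose first that $Z=\{y\}$. Apply (\ref{point}) to $\sigma_y^\infty$, and
let $s_n$ be the isometry onto the $n$th summand. As $s_n^*xs_n\to0$ for
$x\in I_y$, a lift of $Vs_nb(y)$ satisfies (\ref{dom}) when $n$ is large.

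We now argue by induction on $\dim Z$, starting from the empty set. By the
case of a point and compactness, $Z$ is covered by finitely many open sets on
each of which (\ref{dom}) can be achieved with $\epsilon/2$. Shrinking them,
we obtain pairwise disjoint open sets $U_1,\dots,U_n$ and elements
$v_1,\dots,v_n$ such that $v_j$ works on $U_j$ and
$Z'=Z\setminus\bigcup U_j$ has smaller dimension than $Z$.

Enlarge $F$ by the elements $a^*v_jv_j^*a$ and $av_jv_j^*a^*$ for $a\in F$;
these lie in $I$, where $\sigma$ vanishes. The inductive hypothesis gives
$v_0$ and a neighbourhood $U_0$ of $Z'$ on which $v_0$ satisfies (\ref{dom})
with $\epsilon/2$, and on which $v_j^*av_0$ and $v_0^*av_j$ have norm less
than $\epsilon/4$. Choose $f_j\ge0$ supported in $U_j$ with
$\sum_{j=0}^nf_j^2=1$ on $Z$. At each point at most one of $f_1,\dots,f_n$ is
nonzero, so $v=\sum f_jv_j$ satisfies (\ref{dom}). Thus the statement holds
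for $Z=Y$.

The rest is the usual argument of Arveson and Kasparov. Replace $\sigma$ by
$\sigma^\infty$ in the above. A quasicentral approximate unit provides
positive contractions $e_n,u_n\in I$ with $u_ne_n=e_n$, $\sum e_n^2=1$
strictly, and
\[
\sigma^\infty(a)-\sum e_n\sigma^\infty(a)e_n\in I\qquad(a\in\cE^+).
\]
Let $a_1=1,a_2,\dots$ be dense in the unit ball of $\cE^+$, let $h\in I$ be
strictly positive, and choose $\delta_n>0$ with $\sum n\delta_n<1/4$. By
(\ref{dom}) we may choose $w_n\in I$ successively so that, for $j\le n$ and
$m<n$, the elements
\[
w_n^*a_jw_n-u_n\sigma^\infty(a_j)u_n,\qquad w_m^*a_jw_n,\qquad
w_n^*a_jw_m,\qquad hw_n
\]
all have norm less than $\delta_n$. Then $V=\sum w_ne_n$ converges strictly,
$V^*aV-\sigma^\infty(a)\in I$ for all $a$, and $\|V^*V-1\|<1$. On replacing
$V$ by $V(V^*V)^{-1/2}$ we obtain an isometry with
$aV-V\sigma^\infty(a)\in I$.

Finally let $T:I\oplus I\to I$ be a unitary carrying
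$\sigma^\infty\oplus\sigma$ to $\sigma^\infty$. Then
\[
W(\xi,\eta)=(1-VV^*)\xi+VT(V^*\xi,\eta)
\]
has the required property.
\end{proof}

\section{The classification theorem}

\noindent
We begin by recalling ideal--related $KK$-theory. Let $A$ and $B$ be algebras
over a space $X$, so that each open $V\subseteq X$ determines ideals $A(V)$
and $B(V)$. A map $\phi:A\to B$ is {\bf equivariant} if
$\phi(A(V))\subseteq B(V)$ for all $V$; for a map into $M(B)$ we ask that
$\phi(A(V))B\subseteq B(V)$. The group $KK(X;A,B)$ is defined by Kasparov
cycles with equivariant representations. We write products from right to
left, and use the following standard facts (see \cite{ki,mn,bo,g}). Their
proofs are those of the case where $X$ is a point \cite[\S\S17--19]{bk},
since the constructions involved preserve equivariance.

\begin{itemize}
\item[(K1)] Restriction to a locally closed set $Y$ is a functor
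$\alpha\mapsto\alpha_Y$. If $Y$ is open with complement $Z$, then the maps
$\iota:A(Y)\to A$ and $\pi:A\to A(Z)$ are natural, and
$KK^*(X;A(Y),B(Z))=0$.
\item[(K2)] The category $KK(X)$ is triangulated. An extension of $D$ by $I$
which is {\bf semisplit}, meaning that it has an equivariant completely
positive contractive section, gives an exact triangle. Its connecting
morphism is, up to a fixed sign, the class of the extension in
$KK^1(X;D,I)$. If $I$ is stable and two semisplit extensions have the same
class, then their Busby invariants become conjugate by a unitary in $M(I)$
after adding equivariant homomorphisms $D\to M(I)$.
\item[(K3)] If $I$ is stable, every element of $KK(X;D,I)$ is the class
$[\phi,\psi]$ of a pair of equivariant homomorphisms $D\to M(I)$ which agree
modulo $I$. This class is unchanged by simultaneous unitary conjugation, and
$[\phi,\psi]+[\psi,\chi]=[\phi,\chi]$. If $\phi,\psi$ come from homomorphisms
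into an algebra containing $I$ as an ideal which agree modulo $I$, then
$\iota[\phi,\psi]=[\phi]-[\psi]$.
\end{itemize}

\noindent
We also need Kirchberg's theorem \cite{ki,g}: if $I$ and $I'$ are stable,
nuclear and ${\mathcal O}_\infty$--stable with $\Prim I=\Prim I'=Y$, then
every invertible element of $KK(Y;I,I')$ is the class of an equivariant
isomorphism.

\begin{lem}\label{step}
Let $A$ be stable and stratified, $X=\Prim A$, and let $Y$ be an open
stratum. Put $I=A(Y)$ and $D=A/I$, and let $\rho:A\to M(I)$ be the canonical
map. Then the extension $0\to I\to A\to D\to0$ is semisplit. Moreover, for
every equivariant homomorphism $\sigma:D\to M(I)$, the map
$\rho\oplus\sigma\pi$ is unitarily equivalent to $\rho$ modulo $I$.
\end{lem}

\begin{proof}
Regard each $y\in Y$ as a primitive ideal of $A$. For $a\in A$ we have
\[
\|a+\gamma_t(y)\|=\|\gamma_t^{-1}(a)+y\|,\qquad
\|a+\gamma_t(y)+I\|=\|\gamma_t^{-1}(a)+y+I\|.
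\]
By \ref{orbits}, $\|a+y\|$ and $\|a+y+I\|$ are therefore continuous functions
of $y$. Let $\cE$ be the quotient of $C(Y,A)$ by the ideal of functions with
$a(y)\in y$ for all $y$. It is a stable nuclear continuous $C(Y)$--algebra
with fibres $A/y$. The image of $C(Y,I)$ in $\cE$ is a copy of $I$, and
$\cE/I$ is continuous with fibres $A/(y+I)$. As $A/y$ is primitive, $I_y$ is
essential in it, so \ref{absorb} applies to $\cE$.

Take $V=X\setminus\overline{\{y\}}$ in the definition of equivariance. This
shows that the fibre $\sigma_y\pi$ vanishes on $y+I$. Hence $\sigma\pi$
extends to a $C(Y)$--linear homomorphism on $\cE$ which vanishes on $I$, and
the second assertion follows from \ref{absorb}.

Since $\cE/I$ is continuous and nuclear, $\cE\to\cE/I$ has a $C(Y)$--linear
completely positive contractive section $s$ (see \cite{ba}). Now $A$ is the
pullback of $\cE\to\cE/I\leftarrow D$, and $d\mapsto(s(\bar d),d)$ is a
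section of $\pi$, where $\bar d$ is the image of $d$ in $\cE/I$. If
$d\in D(V)$ and $y\in Y\setminus V$, then $\bar d(y)=0$ and so
$s(\bar d)(y)=0$. Thus this section is equivariant.
\end{proof}

\noindent
For a stratum of type (I), $KK(Y;C(Y),C(Y))=K^0(Y)$. The class of a line
bundle is induced by a $C(Y)$--linear automorphism of $C(Y)\otimes\cK$, and
every such automorphism gives the class of a line bundle.

\begin{thm}\label{main}
Let $A$ and $B$ be stable stratified $C^*$--algebras whose primitive ideal
spaces are identified with $X$. For $\alpha\in KK(X;A,B)$ the following are
equivalent:
\begin{itemize}
\item[(i)] $\alpha$ is the class of an equivariant isomorphism $A\to B$;
\item[(ii)] $\alpha$ is invertible and induces an order isomorphism
$K_0(A(Y))\to K_0(B(Y))$ for every stratum $Y$;
\item[(iii)] $\alpha$ is invertible, every stratum has the same type in $A$
and in $B$, and $\alpha_Y$ is the class of a line bundle whenever $Y$ has
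type (I).
\end{itemize}
\end{thm}

\begin{proof}
By \ref{orbits} the two algebras have the same strata. Clearly (i) implies
(ii). If (ii) holds, the types agree by \ref{types}. In type (I) the class
$\alpha_Y\in K^0(Y)$ is the image of $[1]$, so it is the class of a vector
bundle, which has rank one since $\alpha_Y$ is invertible. This gives (iii).

We deduce (i) from (iii) by induction on the number of strata. Choose an open
stratum $Y$ and put $Z=X\setminus Y$. The class $\alpha_Y$ is induced by an
isomorphism $A(Y)\to B(Y)$: this is Kirchberg's theorem in type (P), and the
remark above in type (I). By the inductive hypothesis $\alpha_Z$ is induced
by an isomorphism $A(Z)\to B(Z)$. Using these isomorphisms we regard $A$ and
$B$ as extensions of one algebra $D$ by one ideal $I$, with $\alpha_Y=1$ and
$\alpha_Z=1$.

We first construct some isomorphism $A\to B$. By \ref{step} and (K2) both
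extensions give exact triangles. Since $\alpha\iota_A=\iota_B$, there is
$\delta\in KK(X;D,D)$ such that $(1,\alpha,\delta)$ is a morphism of
triangles. Then $\delta\pi_A=\pi_B\alpha=\pi_A$. As $KK^1(X;I,D)=0$,
composition with $\pi_A$ is injective on $KK(X;D,D)$, so $\delta=1$. Hence
the two extensions have the same class. By (K2) and \ref{step} their Busby
invariants are conjugate by a unitary $U_0\in M(I)$.

View $A$ and $B$ as pullbacks inside $M(I)\oplus D$. Then
$\psi=\Ad U_0\oplus{\rm id}$ is an isomorphism $A\to B$. It is equivariant,
because $(m,d)$ lies in the ideal attached to $V$ exactly when $d\in D(V)$
and $m(y)=0$ for all $y\in Y\setminus V$. Also $[\psi]_Y=1$ and
$[\psi]_Z=1$.

It remains to correct $\psi$. Put $\beta=[\psi]^{-1}\alpha-1\in KK(X;A,A)$,
so that $\pi\beta=0$ and $\beta\iota=0$. The first equation gives
$\beta=\iota\beta'$ with $\beta'\in KK(X;A,I)$. Composition with $\iota$ is
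injective on $KK(X;I,I)$, again because $KK^1(X;I,D)=0$. So the second
equation gives $\beta'\iota=0$, and therefore
\[
\beta=\iota\,\zeta\,\pi\qquad\mbox{for some }\zeta\in KK(X;D,I).
\]
Write $\zeta=[\sigma_1,\sigma_0]$ and put
$\sigma=\sigma_0\oplus(\sigma_0\oplus\sigma_1)^\infty$. Permuting summands
gives a unitary $U$ with
$\Ad U\circ\sigma=\sigma_1\oplus(\sigma_0\oplus\sigma_1)^\infty$. Thus $U$
commutes with $\sigma(D)$ modulo $I$, and $\zeta=[\Ad U\circ\sigma,\sigma]$.

By \ref{step} there is a unitary $W$ such that
$\rho'=W(\rho\oplus\sigma\pi)W^*$ agrees with $\rho$ modulo $I$. The unitary
$U'=W(1\oplus U)W^*$ commutes modulo $I$ with $\rho'(A)$, and hence with
$\rho(A)$. So $\theta=\Ad U'\oplus{\rm id}$ is an equivariant automorphism of
$A$. By (K3),
\begin{align*}
[\Ad U'\rho,\rho]
&=[\Ad U'\rho,\Ad U'\rho']+[\Ad U'\rho',\rho']+[\rho',\rho]\\
&=[\Ad U'\rho',\rho']=\zeta\pi .
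\end{align*}
Applying $\iota$ gives $[\theta]-1=\beta$. Hence $[\psi\theta]=\alpha$.
\end{proof}

\noindent
Combining this with \ref{strat} we obtain the classification of finite higher
rank graph algebras. The two graphs need not have the same rank.

\begin{cor}\label{graphs}
Let $\Lambda$ and $\Gamma$ be finite higher rank graphs, and put
$A=C^*(\Lambda)\otimes\cK$ and $B=C^*(\Gamma)\otimes\cK$.
\begin{itemize}
\item[(i)] $A\cong B$ if and only if there are a homeomorphism
$\Prim A\cong\Prim B=X$ and an invertible $\alpha\in KK(X;A,B)$ inducing
order isomorphisms on the $K_0$-groups of all strata. Every such $\alpha$ is
the class of an isomorphism.
\item[(ii)] Given a homeomorphism $\Prim A\cong\Prim B=X$, let $\phi:A\to B$
be an equivariant homomorphism which induces an isomorphism of ordered
$K$-theory on every simple subquotient. Then $A\cong B$, by an isomorphism
with the same $KK(X)$-class as $\phi$.
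\end{itemize}
\end{cor}

\begin{proof}
Only (ii) requires proof. Let $Y$ be a stratum. By the UCT, $\phi_Y$ is a
$KK$-equivalence on every fibre, and so it is invertible in $KK(Y)$ by
\cite{d}. By \ref{step} and induction on the number of strata, $[\phi]$ is
invertible. The types agree, since they are detected by the order on $K_0$ of
the fibres. In type (I), $\phi_Y$ takes a rank one projection to a rank one
projection, so its class is that of a line bundle. Thus \ref{main}(iii)
holds.
\end{proof}

\begin{example}
In \ref{main} it would not be enough to require positivity on simple
subquotients. Consider the $4$-graph $T_4$ of \cite[1.7(iii)]{kp}, whose
algebra is $C({\bf T}^4)$. If $x\in K^0({\bf T}^4)$ is nonzero with rank zero
and $c_1(x)=0$, then $1+x$ is invertible and is the identity on every fibre,
but it is not the class of a line bundle.
\end{example}

\section{The class of the unit}

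\noindent
To pass from stable isomorphism to isomorphism we need a cancellation
property for full projections. Here the dimensions of the closed strata of
type (I) play a part.

\begin{lem}\label{cancel}
Let $A$ be stable and stratified, and suppose that every closed stratum of
type (I) has dimension at most two. Let $p,q\in A$ be full projections.
\begin{itemize}
\item[(i)] Every element of $K_1(A)$ is the class of a unitary in $pAp$.
\item[(ii)] If $[p]=[q]$ in $K_0(A)$, then $p$ and $q$ are equivalent.
\end{itemize}
\end{lem}

\begin{proof}
We use induction on the number of strata. If every open stratum is closed,
then $A$ is the direct sum of its strata by \ref{orbits}. In type (P) the
projections are full and properly infinite, and both assertions are due to
Cuntz \cite{c}. In type (I) they hold because, over a torus $Y$ of dimension
at most two, vector bundles split into line bundles and are determined by
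rank and first Chern class, while $K^1(Y)=[Y,{\bf T}]$.

Otherwise let $Y$ be an open stratum which is not closed, and put $I=A(Y)$,
$D=A/I$ and $J=pIp$. For $y\in Y$ we have $A/y\neq I_y$. Since $p$ is full,
its image in $A/y$ is not in $I_y$. As $I_y$ is essential, $J_y$ has no unit;
being elementary or purely infinite simple, it is stable. So $J$ is stable by
\cite{hrw}. Consequently $M(J)/J$ is $K_1$--injective (see \cite{gr}), and
each of its unitaries of index zero lifts to a unitary in $M(J)$. Note that
$pAp$ is the pullback of $M(J)$ and $\bar pD\bar p$, where $\bar p=\pi(p)$.

For (i), the image in $K_1(D)$ of a given class is represented by a unitary
of $\bar pD\bar p$, by induction. This unitary has index zero, so it lifts to
a unitary of $pAp$. The remaining discrepancy comes from $K_1(J)$, and is
represented by a unitary in $p+J$ since $J$ is stable.

For (ii), by induction there is a partial isometry $v\in D$ from $\bar p$ to
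$\bar q$. The triple $(p,q,v)$ defines a class in $K_0(I)$ whose image in
$K_0(A)$ is zero. This class is therefore the index of an element of
$K_1(D)$. By (i) for $D$, we may make it zero by multiplying $v$ by a unitary
of $\bar pD\bar p$. Since $pIp$ and $qIq$ are stable and full in $I$, the
Hilbert modules $pI$ and $qI$ are isomorphic \cite{bgr}. So there is
$w\in M(I)$ with $w^*w=\rho(p)$ and $ww^*=\rho(q)$. The image of $w^*v$ in
$M(J)/J$ is a unitary of index zero; lift it to a unitary $u\in M(J)$. Then
$(wu,v)\in A$ is a partial isometry from $p$ to $q$.
\end{proof}

\begin{cor}
Let $\Lambda$ and $\Gamma$ be finite higher rank graphs. Suppose that
$\Gamma$ has rank at most two, or that $C^*(\Gamma)$ has no finite
dimensional representations. Then $C^*(\Lambda)\cong C^*(\Gamma)$ if and only
if there is an element $\alpha$ as in \ref{graphs}(i) with
$\alpha_*[1]=[1]$.
\end{cor}

\begin{proof}
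A stratum has dimension at most the rank of the graph, and a closed stratum
of type (I) of a unital algebra gives finite dimensional representations. So
\ref{cancel} applies to $C^*(\Gamma)\otimes\cK$. If $\phi$ is an isomorphism
with class $\alpha$, then $\phi(1\otimes e_{11})$ is equivalent to
$1\otimes e_{11}$, and the corresponding corners are isomorphic. The converse
is clear.
\end{proof}

\noindent
We do not know whether this corollary holds for all finite graphs of rank
three or more.

\section{Compact quantum groups}

\noindent
Let $K$ be a simply connected compact semisimple Lie group of rank $k$, with
maximal torus $T$ and Weyl group $W$. Fix a reduced word
$w=s_{i_1}\cdots s_{i_l}$ for each $w\in W$. Put
$H_w=\ell^2({\bf N})^{\otimes l}$, with basis $e_{\bf n}$ for
${\bf n}\in{\bf N}^l$, and let $\Omega=e_{\bf 0}$. For a dominant weight
$\lambda$ let $\cB(\lambda)$ be its crystal, with highest element
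$b_\lambda$, operators $\tilde e_i,\tilde f_i$ and string lengths
$\varepsilon_i,\varphi_i$.

For $0<q<1$, orthonormalise the global basis of the simple module of highest
weight $\lambda$, and let $c^\lambda_{b,b'}\in C(K_q)$ be the resulting
matrix coefficients. The elements $x^\lambda_b=c^\lambda_{b,b_\lambda}$
generate $C(K_q)$, and right translation by $t\in T$ multiplies
$x^\lambda_b$ by $t^\lambda$. Each simple root gives a representation $\pi_i$
on $\ell^2({\bf N})$. Soibelman's representations on $H_w$ are given by
\begin{equation}\label{soib}
\pi_{w,t}(x^\lambda_b)=t^\lambda\sum
\pi_{i_1}(c^\lambda_{b_0,b_1})\otimes\cdots\otimes
\pi_{i_l}(c^\lambda_{b_{l-1},b_l}),
\end{equation}
where the sum is over all chains with $b_0=b$ and $b_l=b_\lambda$. We write
$\pi_w$ for the resulting map into $C(T,B(H_w))$. The following results are
known.

\begin{itemize}
\item[(Q1)] (Soibelman \cite{so}; Neshveyev and Tuset \cite{nt}.) For
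$0<q<1$ the $\pi_{w,t}$ are a complete list of inequivalent irreducible
representations. The topology they induce on $W\times T$ does not depend on
$q$. If $w_0$ is the longest element, then $\pi_{w_0}$ is faithful. The
direct sum of the $\pi_w$ with $w$ of length $m$ maps the common kernel of
those of smaller length onto $\bigoplus_wC(T,\cK(H_w))$.
\item[(Q2)] (Matassa and Yuncken \cite{my}.) The operators
$\pi_i(c^\lambda_{b,b'})$ extend norm continuously to $q\in[0,1)$. Let $S$ be
the unilateral shift and $R=1-SS^*$. At $q=0$, up to signs which will not
matter,
\[
\pi_i(c^\lambda_{b,b'})=
\begin{cases}
S^{\varepsilon_i(b')}S^{*\varphi_i(b)}&\mbox{if }b=b',\\
S^{\varepsilon_i(b')}RS^{*\varphi_i(b)}&\mbox{if }b=\tilde f_i^{\,a}b'
\mbox{ with }a>0,\\
0&\mbox{otherwise.}
\end{cases}
\]
The limits of the $\pi_{w_0}(x^\lambda_b)$ generate a copy of
$C^*(\Lambda_K)$, where $\Lambda_K$ is a finite $k$-graph, and translation by
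$T\cong{\bf T}^k$ is the gauge action.
\end{itemize}

\noindent
We also need Kashiwara's results \cite{ka} on the Demazure crystal
$\cB_w(\lambda)$, the set of nonzero elements
$\tilde f_{i_1}^{a_1}\cdots\tilde f_{i_l}^{a_l}b_\lambda$. It has the
character of the Demazure module, and it meets each $i$-string in the empty
set, the top element or the whole string. If $\lambda$ is regular, it
contains the element of weight $v\lambda$ exactly when $v\le w$ in the Bruhat
order. Our first task is to show that the representations do not degenerate
in the limit.

\begin{lem}\label{crystal}
Let $q=0$ and $w\in W$.
\begin{itemize}
\item[(i)] Let $\lambda$ be regular and let $b$ have weight $w\lambda$. Then
$\pi_v(x^\lambda_b)=0$ unless $v\ge w$, and $\pi_{w,t}(x^\lambda_b)$ is
$\pm t^\lambda$ times the projection onto ${\bf C}\Omega$.
\item[(ii)] Every $e_{\bf n}\in H_w$ equals
$\pm\pi_{w,1}(x^\lambda_b)^*\Omega$ for some $\lambda$ and $b$.
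\end{itemize}
\end{lem}

\begin{proof}
Put $w_j=s_{i_{j+1}}\cdots s_{i_l}$. In a nonzero term of (\ref{soib}) each
$b_{j-1}$ is obtained from $b_j$ by a power of $\tilde f_{i_j}$, so
$b_j\in\cB_{w_j}(\lambda)$. Applied to $v$, this gives the first assertion
of (i). Suppose $b_{j-1}$ has weight $w_{j-1}\lambda$. Then it is the bottom
of an $i_j$-string of positive length, and it does not lie in
$\cB_{w_j}(\lambda)$. Hence $b_j$ is the top of that string, which has weight
$w_j\lambda$. So a single chain contributes, and each of its factors is
$\pm R$.

For (ii) take $b\in\cB_w(\lambda)$. The adjoint of the $j$th factor kills
$e_0$ unless $\varepsilon_{i_j}(b_j)=0$. So only one chain contributes to
$\pi_{w,1}(x^\lambda_b)^*\Omega$, namely that in which $b_j$ is the top of
the $i_j$-string through $b_{j-1}$. This chain satisfies
$b_j\in\cB_{w_j}(\lambda)$, so it does end at $b_\lambda$. We obtain
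\[
\pi_{w,1}(x^\lambda_b)^*\Omega=\pm e_{\bf n},\qquad
n_j=\varphi_{i_j}(b_{j-1}).
\]
As $b_{j-1}$ is determined by $b_j$ and $n_j$, the map $b\mapsto{\bf n}$ is
injective. Moreover
${\rm wt}(b_{j-1})=s_{i_j}{\rm wt}(b_j)+n_j\alpha_{i_j}$, whence
\[
{\rm wt}(b)=w\lambda+\sum n_j\beta_j,\qquad
\beta_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}.
\]

The $\beta_j$ are the positive roots which $w^{-1}$ makes negative. Fix
$\beta$, and take $\lambda$ far from the walls. In the classical module of
highest weight $\lambda$, apply to the extremal vector of weight $w\lambda$
the ordered monomials of weight $\beta$ in the root vectors of the $\beta_j$.
The results are linearly independent by the Poincar\'e--Birkhoff--Witt
theorem, and they lie in the Demazure module. So $\cB_w(\lambda)$ has at
least as many elements of weight $w\lambda+\beta$ as there are solutions of
$\sum n_j\beta_j=\beta$. By injectivity every solution occurs.
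\end{proof}

\begin{thm}\label{quantum}
For every $q\in(0,1)$ there is an isomorphism $C(K_q)\cong C^*(\Lambda_K)$
which carries right translation by $T$ to the gauge action.
\end{thm}

\begin{proof}
Fix $q_0\in(0,1)$ and put $Y=[0,q_0]$. List $W$ in order of nondecreasing
length. For an initial segment $L$ let
\[
\cA^L\subseteq\bigoplus_{w\in L}C(Y\times T,B(H_w))
\]
be generated by $C(Y)$ and the functions (\ref{soib}), and let $A^L_q$ be its
fibre at $q$. By (Q1), $A^W_q=C(K_q)$ for $q>0$. The inequality
$\|\pi_w(a)\|\le\|\pi_{w_0}(a)\|$ persists at $q=0$ by continuity, so
$A_0^W=C^*(\Lambda_K)$.

Let $w$ be the last element of $L$ and $L'=L\setminus\{w\}$. We claim that
\begin{equation}\label{kernel}
\ker(\cA^L\to\cA^{L'})=C(Y\times T,\cK(H_w)).
\end{equation}
By (Q1) the kernel of $A^L_q\to A^{L'}_q$ is $C(T,\cK(H_w))$ for $q>0$. At
$q=0$ the kernel contains $C(T,\cK(H_w))$ by \ref{crystal}, since the regular
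dominant weights generate the weight lattice. For any $a\in\cA^L$ and $q>0$,
the distance from $\pi_w(a(q))$ to $C(T,\cK(H_w))$ is at most the norm of the
image of $a(q)$ in $A_q^{L'}$. Letting $q\to0$ shows that the kernel at $0$
is no larger. Thus the left side of (\ref{kernel}) is a closed
$C(Y)$--submodule of the right side with the same fibres, and the claim
follows.

Put $I_w=C(Y)\otimes\cK(H_w\otimes\ell^2)$. We shall find unitaries
$U_w\in M(I_w)$, independent of $t$ and with $U_w(0)=1$, such that
$\Ad\bigoplus_{w\in L}U_w$ maps $C(Y,A_0^L\otimes\cK)$ onto
$\cA^L\otimes\cK$ for every $L$. For $w=1$ take $U_w=1$.

Suppose this has been done for $L'$. Let $\Theta$ be the resulting
isomorphism and put $D=A_0^{L'}\otimes\cK$. By (\ref{kernel}), lifting
$\Theta(d)$ to $\cA^L\otimes\cK$ and applying $\pi_{w,1}$ defines a Busby
invariant
\[
\tau:C(Y,D)\to M(I_w)/I_w .
\]
Let $\tau^0$ be the corresponding invariant for the constant field
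$C(Y,A_0^L\otimes\cK)$. The two agree at $q=0$.

For $q>0$ the kernel of $\tau_q$ is the intersection of the kernels of the
$\pi_{v,t}$, taken over the points $(v,t)\ne(w,1)$ in the closure of $(w,1)$.
Now $\Theta_q$ conjugates each $\pi_{v,t}$ by a unitary, and the closure does
not depend on $q$ by (Q1). Hence $\ker\tau_q$ is one ideal $N$ of $D$ for all
$q>0$. Since $\|\tau_q(d)\|$ is continuous on $Y$, also $\ker\tau_0=N$.

Thus $\tau$ and $\tau^0$ define fibrewise essential extensions of $C(Y,D/N)$
by $I_w$, and \ref{absorb} applies to both. Their restrictions to the
constant functions have the same class in $KK^1(D/N,C(Y))$, as evaluation at
$0$ is an isomorphism on this group. So they become unitarily equivalent
after adding homomorphisms $D/N\to M(I_w)$. These extend $C(Y)$--linearly to
$C(Y,D/N)$, and are therefore absorbed. Hence $\tau=\Ad U\circ\tau^0$ for a
unitary $U\in M(I_w)$. The constant unitary $U(0)$ commutes with the image of
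$\tau^0$, so we may take $U_w=UU(0)^*$.

By (\ref{kernel}), $\cA^L\otimes\cK$ consists of the pairs $(\Theta(d),m)$,
where $m:T\to M(I_w)$ is norm continuous and $m(t)$ lifts
$\tau(\gamma_t(d))$ for every $t$; here $\gamma$ denotes translation. The
constant field has the same description in terms of $\tau^0$. So conjugation
by $U_w$ completes the inductive step.

For $L=W$ we obtain a $T$--equivariant $C(Y)$--linear isomorphism from
$C(Y,C^*(\Lambda_K)\otimes\cK)$ onto $\cA^W\otimes\cK$ which is the identity
at $q=0$. The preimage of $1\otimes e_{11}$ is a continuous path $p_q$ of
$T$--invariant projections, with $p_0=1\otimes e_{11}$. Hence $p_q$ and $p_0$
are equivalent in the fixed point algebra, and the corners they determine are
equivariantly isomorphic. These corners are $C(K_q)$ and $C^*(\Lambda_K)$.
\end{proof}

\begin{cor}
Let $0<q<1$.
\begin{itemize}
\item[(i)] The algebra $C(K_q/T)$ of the quantum flag manifold is isomorphic
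to the AF core of $C^*(\Lambda_K)$.
\item[(ii)] For every compact connected semisimple Lie group $G$ of rank $k$,
$C(G_q)$ is the $C^*$--algebra of a finite $k$-graph.
\end{itemize}
\end{cor}

\begin{proof}
For (i) take fixed points under $T$. For (ii) write $G=K/F$ with $F$ finite
and central, so that $C(G_q)=C(K_q)^F$. The sublattice
$F^\perp\subseteq{\bf Z}^k$ has finite index. It has a basis of strictly
positive vectors: extend a primitive strictly positive vector of $F^\perp$ to
a basis, and add large multiples of it to the other members. Such a basis
defines an injective morphism $f:{\bf N}^k\to{\bf N}^k$ with cofinal image.
By \ref{quantum} and \cite[Remark 3.6]{kp},
\[
C(G_q)\cong C^*(\Lambda_K)^F\cong C^*(f^*(\Lambda_K)).\qedhere
\]
\end{proof}

\begin{thebibliography}{ERRS}

\bibitem[BL]{bl} S.~Barlak and X.~Li.
\newblock Cartan subalgebras and the UCT problem.
\newblock {\em Adv. Math.}, {\bf 316} (2017).

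\bibitem[Ba]{ba} A.~Bauval.
\newblock $RKK(X)$-nucl\'earit\'e (d'apr\`es G.~Skandalis).
\newblock {\em $K$-Theory}, {\bf 13} (1998).

\bibitem[Bk]{bk} B.~Blackadar.
\newblock {\em $K$-theory for operator algebras.}
\newblock Second edition, Cambridge University Press, 1998.

\bibitem[Bn]{bn} E.~Blanchard.
\newblock Subtriviality of continuous fields of nuclear $C^*$--algebras.
\newblock {\em J. Reine Angew. Math.}, {\bf 489} (1997).

\bibitem[Bo]{bo} A.~Bonkat.
\newblock {\em Bivariante $K$-Theorie f\"ur Kategorien projektiver Systeme
von $C^*$-Algebren.}
\newblock Thesis, M\"unster, 2002.

\bibitem[BCS]{bcs} J.~Brown, L.O.~Clark and A.~Sierakowski.
\newblock Purely infinite $C^*$--algebras associated to \'etale groupoids.
\newblock {\em Ergod. Th. \& Dyn. Sys.}, {\bf 35} (2015).

\bibitem[BGR]{bgr} L.G.~Brown, P.~Green and M.A.~Rieffel.
\newblock Stable isomorphism and strong Morita equivalence of
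$C^*$--algebras.
\newblock {\em Pacific J. Math.}, {\bf 71} (1977).

\bibitem[CN]{cn} J.~Christensen and S.~Neshveyev.
\newblock The primitive spectrum of $C^*$--algebras of \'etale groupoids with
abelian isotropy.
\newblock {\em Preprint} (2024).

\bibitem[C]{c} J.~Cuntz.
\newblock $K$-theory for certain $C^*$--algebras.
\newblock {\em Ann. of Math.}, {\bf 113} (1981).

\bibitem[D]{d} M.~Dadarlat.
\newblock Fiberwise $KK$-equivalence of continuous fields of $C^*$--algebras.
\newblock {\em J. $K$-Theory}, {\bf 3} (2009).

\bibitem[ERR]{err} S.~Eilers, G.~Restorff and E.~Ruiz.
\newblock Classifying $C^*$--algebras with both finite and infinite
subquotients.
\newblock {\em J. Funct. Anal.}, {\bf 265} (2013).

\bibitem[ERRS]{errs} S.~Eilers, G.~Restorff, E.~Ruiz and A.P.W.~S{\o}rensen.
\newblock The complete classification of unital graph $C^*$--algebras:
geometric and strong.
\newblock {\em Duke Math. J.}, {\bf 170} (2021).

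\bibitem[EK]{ek} G.A.~Elliott and D.~Kucerovsky.
\newblock An abstract Voiculescu--Brown--Douglas--Fillmore absorption
theorem.
\newblock {\em Pacific J. Math.}, {\bf 198} (2001).

\bibitem[G]{g} J.~Gabe.
\newblock Classification of ${\mathcal O}_\infty$--stable $C^*$--algebras.
\newblock {\em Mem. Amer. Math. Soc.}, {\bf 293} (2024).

\bibitem[GR]{gr} J.~Gabe and E.~Ruiz.
\newblock The unital Ext-groups and classification of $C^*$--algebras.
\newblock {\em Glasg. Math. J.}, {\bf 62} (2020).

\bibitem[Gi1]{gi1} O.~Giselsson.
\newblock $q$-independence of the Jimbo--Drinfeld quantization.
\newblock {\em Comm. Math. Phys.}, {\bf 376} (2020).

\bibitem[Gi2]{gi2} O.~Giselsson.
\newblock Quantum $SU(3)$ as the $C^*$--algebra of a $2$-graph.
\newblock {\em Preprint} (2023).

\bibitem[HRW]{hrw} I.~Hirshberg, M.~R{\o}rdam and W.~Winter.
\newblock $C_0(X)$--algebras, stability and strongly self-absorbing
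$C^*$--algebras.
\newblock {\em Math. Ann.}, {\bf 339} (2007).

\bibitem[HS]{hs} J.H.~Hong and W.~Szyma\'nski.
\newblock Quantum spheres and projective spaces as graph algebras.
\newblock {\em Comm. Math. Phys.}, {\bf 232} (2002).

\bibitem[Ka]{ka} M.~Kashiwara.
\newblock The crystal base and Littelmann's refined Demazure character
formula.
\newblock {\em Duke Math. J.}, {\bf 71} (1993).

\bibitem[Ki]{ki} E.~Kirchberg.
\newblock Das nicht-kommutative Michael-Auswahlprinzip und die Klassifikation
nicht-einfacher Algebren.
\newblock In {\em $C^*$--algebras (M\"unster, 1999)}, Springer, 2000.

\bibitem[KP]{kp} A.~Kumjian and D.~Pask.
\newblock Higher rank graph $C^*$--algebras.
\newblock {\em New York J. Math.}, {\bf 6} (2000), 1--20.

\bibitem[MY]{my} M.~Matassa and R.~Yuncken.
\newblock Crystal limits of compact semisimple quantum groups as higher-rank
graph algebras.
\newblock {\em J. Reine Angew. Math.}, {\bf 802} (2023).

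\bibitem[MN]{mn} R.~Meyer and R.~Nest.
\newblock $C^*$--algebras over topological spaces: the bootstrap class.
\newblock {\em M\"unster J. Math.}, {\bf 2} (2009).

\bibitem[NT]{nt} S.~Neshveyev and L.~Tuset.
\newblock Quantized algebras of functions on homogeneous spaces with Poisson
stabilizers.
\newblock {\em Comm. Math. Phys.}, {\bf 312} (2012).

\bibitem[P]{p} D.~Pask.
\newblock Nuclear dimension, pure infiniteness and real rank for higher rank
graph $C^*$--algebras.
\newblock {\em Preprint}, arXiv:2607.27691.

\bibitem[PPV]{ppv} M.~Pimsner, S.~Popa and D.~Voiculescu.
\newblock Homogeneous $C^*$--extensions of $C(X)\otimes K(H)$, I.
\newblock {\em J. Operator Theory}, {\bf 1} (1979).

\bibitem[RSY]{rsy} I.~Raeburn, A.~Sims and T.~Yeend.
\newblock Higher-rank graphs and their $C^*$--algebras.
\newblock {\em Proc. Edinb. Math. Soc.}, {\bf 46} (2003).

\bibitem[R]{r} M.~R{\o}rdam.
\newblock Classification of extensions of certain $C^*$--algebras by their
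six term exact sequences in $K$-theory.
\newblock {\em Math. Ann.}, {\bf 308} (1997).

\bibitem[SW]{sw} A.~Sims and D.P.~Williams.
\newblock The primitive ideals of some \'etale groupoid $C^*$--algebras.
\newblock {\em Algebr. Represent. Theory}, {\bf 19} (2016).

\bibitem[So]{so} Ya.S.~Soibelman.
\newblock The algebra of functions on a compact quantum group, and its
representations.
\newblock {\em Leningrad Math. J.}, {\bf 2} (1991).

\end{thebibliography}
\end{document}
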